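\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\gerX}{\mathfrak{X}}
\newcommand{\gern}{\mathfrak{n}}
\newcommand{\Ha}{\operatorname{Ha}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

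\begin{document}

\title[Canonical subgroups over Shimura varieties]
{The Radius of the Canonical Subgroup\\ over Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary unramified reductive group, we construct the canonical
parabolic structure of level $p^n$ on a domain cut out by explicit linear
inequalities in the valuations of the partial Hasse invariants. The ordinary
locus may be empty. We characterize the image of the section in level $p$, and
we show that the radius obtained is optimal, at every level, for a large class
of Shimura varieties.
\end{abstract}

\maketitle

\section{Introduction}

Lubin and Katz \cite{Katz} found that an elliptic curve over a $p$-adic ring
has a distinguished subgroup of order $p$ once the valuation of its Hasse
invariant is smaller than $p/(p+1)$. Iteration gives a distinguished cyclic
subgroup of order $p^n$ below $p^{2-n}/(p+1)$. The exact constants matter in
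applications: the analytic continuation arguments of Buzzard--Taylor \cite{BT}
and Kassaei \cite{Kassaei} follow the $U_p$ operator across the entire
supersingular annulus.

In higher dimension, canonical subgroups were constructed by Abbes--Mokrane
\cite{AM}, Tian \cite{Tian}, Fargues \cite{Fargues} and Rabinoff
\cite{Rabinoff}, among others. Hattori \cite{Hattori} reached the Katz--Lubin
bound for truncated Barsotti--Tate groups when $p>2$. For Hilbert modular
varieties, Goren and Kassaei \cite{GK} obtained a finer result, with one
inequality
\[
\nu_\beta+p\,\nu_{\sigma^{-1}\circ\beta}<p^{2-n}
\]
for each partial Hasse invariant. When the ordinary locus is empty, the
subgroup has to be replaced by a filtration. This case was studied for PEL data
by Bijakowski \cite{Bij} and Hernandez \cite{Her}. The main theorem of
\cite{Her}, for an unramified action of degree $f$, asks that $p$ be large and
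that the $\mu$-ordinary Hasse invariant have valuation less than
$1/(2p^{f(n-1)})$. For general groups, Takaya \cite{Takaya} extends the
canonical filtration to neighbourhoods of the ordinary locus. The preprint
\cite{CSP}, which is the work closest to ours, constructs canonical reductions
and partial Hasse invariants in a group-theoretic setting and compares them
with those of Hernandez.

\medskip

\noindent The introduction of \cite{GK} poses a problem for general Shimura
varieties with good reduction: describe explicitly a region to which the
canonical section extends, and identify the image of the section. We show that
the inequalities of \cite{GK} answer it for every unramified group, once $p$ is
replaced by suitable powers of $p$ that can be read off the Dynkin diagram. We
also prove that the resulting radius cannot be increased, under a mild
condition on the diagram.

\medskip

\noindent Here are the precise statements. Let $G$ be a reductive group over
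$\ZZ_p$, with set of simple roots $\Delta$, permuted by Frobenius $\sigma$. Let
$\mu$ be a dominant cocharacter. Put
\[
\BB=\{\alpha\in\Delta:\langle\alpha,\mu\rangle>0\},\qquad
\Sigma=\textstyle\bigcup_j\sigma^j\BB .
\]
Let $P\subset G$ be the standard parabolic subgroup whose Levi factor has
simple roots $\Delta-\Sigma$. It is defined over $\ZZ_p$. For $\alpha\in\BB$,
let $m_\alpha\geq1$ be least such that $\alpha^-:=\sigma^{-m_\alpha}\alpha$
lies in $\BB$, and put $q_\alpha=p^{m_\alpha}$. Write
$\alpha\mapsto\alpha^{+j}$ for the $j$-th iterate of the inverse of the
permutation $\alpha\mapsto\alpha^-$. For $n\geq1$ define
\[
\Gamma_n=\Big\{H\in\RR_{\geq0}^{\BB}:\;
H_\alpha+q_\alpha H_{\alpha^-}<
q_\alpha\prod_{j=0}^{n-2}q_{\alpha^{+j}}^{-1},\quad\forall\alpha\in\BB\Big\}.
\]
If all the $q_\alpha$ are equal to $q$, the right hand side is $q^{2-n}$.

Let $\gerX$ be a smooth $p$-adic formal scheme over $W(\overline{\FF}_p)$ with
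a prismatic $G$-torsor of type $\mu$ (\S\ref{sub:flag}). By Imai--Kato--Youcis
\cite{IKY}, the completed integral canonical model of a Shimura variety of
abelian type at an odd hyperspecial prime is an example, with $G$ the group
denoted $\mathcal G^c$ there. See Madapusi--Youcis \cite{MY} for further
Shimura varieties. Let $X$ be the adic generic fibre of $\gerX$, and let
$\pi\colon Y_n\to X$ be the finite \'etale cover classifying $P$-structures of
level $p^n$. On the special fibre there are partial Hasse invariants
$\Ha_\alpha$, $\alpha\in\BB$. Their truncated valuations form a vector $\nu(x)$
for each rank one point $x$ of $X$. Let $\calU_n\subset X$ be the open subspace
given by $\nu(x)\in\Gamma_n$.

\medskip

\noindent{\bf Theorem A.} \emph{For every $n\geq1$ there is a section
\[
s_n\colon\calU_n\longrightarrow Y_n
\]
of $\pi$. These sections are compatible as $n$ varies. Over the
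$\mu$-ordinary locus they are given by the unit root lines of Frobenius.}

\medskip

\noindent The theorem holds for every $p$, and $\mu$ need not be minuscule. For
Hilbert modular varieties, $\calU_n$ is the region of \cite{GK} away from the
cusps. If $G^{\rm ad}$ is absolutely simple and $\mu$ is minuscule and
non-central, there is one Hasse invariant, and $\calU_n$ is given by
\[
\nu(x)<\frac{q^{2-n}}{q+1}.
\]
Here $q=p$ if the image of $\mu$ in $G^{\rm ad}$ is defined over $\ZZ_p$, as in
the Siegel case. For a unitary group of signature $(a,b)$, $a\neq b$, at an
inert prime, $q=p^2$.

The rank one points $y$ of $Y_1$ also carry a vector of valuations $\nu(y)$,
which generalizes the valuation cube of \cite{GK}; see \S\ref{sub:val}.

\medskip

\noindent{\bf Theorem B.} \emph{Consider rank one points.
\begin{enumerate}
\item The image of $s_1$ is $\{y:\nu(y)\in\Gamma_1\}$, and
$\nu(s_1(x))=\nu(x)$.
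\item For $\alpha\in\BB$, the $\alpha$-component of $s_1(x)$ is congruent to
the image of Frobenius modulo $p^{1-\nu_\alpha(x)}$.
\item Suppose that $\gerX$ comes from a Shimura variety as in \cite{IKY} and
that $\mu$ is defined over $\ZZ_p$. Let $x\in\calU_2$ be a classical point, and
let $x'$ be its Hecke translate along $s_1(x)$. Then
$\nu_\alpha(x')=p\,\nu_{\sigma^{-1}\alpha}(x)$ for all $\alpha\in\BB$.
\end{enumerate}}

\medskip

\noindent For a rational vector $H$ with entries in $[0,1)$, let $X[H]$ be the
open subspace where $\nu_\alpha\leq H_\alpha$ for all $\alpha$. The next
theorem assumes that $\gerX$ is versal (Definition~\ref{dfn:versal}), as the
Shimura varieties above are.

\medskip

\noindent{\bf Theorem C.} \emph{Let $\gerX$ be versal. Let $O\subset\Sigma$ be
a $\sigma$-orbit of pairwise orthogonal roots, and suppose that $q_\alpha=q$
for all $\alpha\in O\cap\BB$. Put $H_\alpha=q^{2-n}/(q+1)$ for
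$\alpha\in O\cap\BB$, and $H_\alpha=0$ otherwise. Then no section of $Y_n$ over
$X[H]$ agrees with $s_n$ on $X[H]\cap\calU_n$.}

\medskip

\noindent The hypothesis on $O$ always holds if $\mu$ is defined over $\ZZ_p$.
It also holds if $G^{\rm ad}$ is absolutely simple, except for unitary groups
of signature $(r,r+1)$ at inert primes. Outside that exception,
$q^{2-n}/(q+1)$ is therefore the exact radius for absolutely simple groups.

The proofs do not use subgroup schemes. A level structure is a fixed point of
Frobenius on the flag variety $G/P$ over a ring of truncated Witt vectors. The
canonical one is the fixed point that attracts a generic integral flag
(Proposition~\ref{prop:attract}). Finding a unit root line by iterating
Frobenius is an old idea of Dwork and Katz, and in level one our estimate is a
form of Hattori's successive approximation in a Breuil--Kisin module
\cite{Hattori}. Higher levels are usually reached by dividing by the canonical
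subgroup and repeating. For a general group there is no isogeny of level $p$ to
divide by. We work instead in rings of Witt vectors whose digits have poles of
prescribed orders (\S\ref{sub:rings}), and treat level $p^n$ in one step. These
pole orders are attained, and this yields Theorem~C.

The limits of the paper should be stated plainly. That the canonical structure
overconverges to some extent was known. What we add is the explicit domain for
general $G$ and $n$, and its optimality. We prove no new classicality or
modularity theorem, and we do not treat the cusps. Optimality is proved only at
the boundary points named in Theorem~C. We have not compared our invariants
term by term with those of \cite{CSP}.

\medskip

\noindent{\bf\textsc{Notation}}. Let $\FF=\overline{\FF}_p$ and $W=W(\FF)$.
Roots and weights refer to a maximal torus and a Borel subgroup of $G$ defined
over $\ZZ_p$. Let $\calF=G/P$. Let $C$ be a completed algebraic closure of
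$W[1/p]$, and let $t=p^\flat\in C^\flat$. We fix compatible powers $t^a$,
$a\in\QQ$. Valuations of rank one are normalized by $v(p)=1$ and $v(t)=1$.
Square brackets denote Teichm\"uller lifts. The space $\PP(V)$ parameterizes
lines in $V$.

\section{Hasse invariants in positive characteristic}

\subsection{Frobenius on the flag variety}\label{sub:flag}

For $\gamma\in\Sigma$, let $V_\gamma$ be the Weyl module over $W$ whose highest
weight is the fundamental weight $\varpi_\gamma$. It is a representation of the
simply connected cover of $G^{\rm ad}$, and a projective representation of $G$.
Write
\[
V_\gamma=We_\gamma\oplus V'_\gamma,
\]
where $e_\gamma$ has highest weight and $V'_\gamma$ is the sum of the other
weight spaces. We use the following standard facts \cite{Jantzen}.
\begin{itemize}
\item Every weight of $V'_\gamma$ is $\varpi_\gamma-\gamma$ minus a sum of
simple roots.
\item Over an algebraically closed field, the translates of $e_\gamma$ span
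$V_\gamma$.
\item The lines $We_\gamma$ define a closed immersion
$\calF_W\to\prod_{\gamma\in\Sigma}\PP(V_\gamma)$.
\item There are $\sigma$-linear bijections $V_{\sigma^{-1}\gamma}\to V_\gamma$,
compatible with $\sigma$ on $G$, which take $e_{\sigma^{-1}\gamma}$ to
$e_\gamma$.
\end{itemize}

Let $(A,(\xi))$ be a bounded prism over $W$, with Frobenius $\varphi$
\cite{BS}. We also write $\varphi$ for the induced maps on $G(A)$ and
$\calF(A)$, and for the map $V_{\sigma^{-1}\gamma}\otimes A\to V_\gamma\otimes
A$. Consider a $G$-torsor $\calP$ over $A$ with an isomorphism
$\varphi^*\calP[1/\xi]\cong\calP[1/\xi]$.

\begin{dfn}
A \emph{frame} of $\calP$ is a trivialization in which Frobenius takes the form
\[
\Phi=\mu(\xi)^{-1}k\,\varphi,\qquad k\in G(A),
\]
together with lifts $k_\gamma\in\GL(V_\gamma\otimes A)$ of $k$. We say that
$\calP$ is \emph{of type $\mu$} if it has frames $(p,\xi)$-completely \'etale
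locally. A \emph{prismatic $G$-torsor of type $\mu$} on $\gerX$ is a system of
such torsors on the absolute prismatic site of $\gerX$, compatible with base
change.
\end{dfn}

This is called type $-\mu$ in \cite{Ito,IKY}. The definition there only asks
that the matrix of Frobenius lie locally in $G(A)\mu(\xi)^{-1}G(A)$. A change
of trivialization removes the left factor, and the lifts $k_\gamma$ exist
Zariski locally.

Fix a frame. Let $D_\gamma$ act on the weight space of weight $\lambda$ in
$V_\gamma\otimes A$ by $\xi^{\langle\varpi_\gamma-\lambda,\mu\rangle}$. Put
\[
F_\gamma=D_\gamma k_\gamma\varphi\colon\;
V_{\sigma^{-1}\gamma}\otimes A\longrightarrow V_\gamma\otimes A .
\]
After inverting $\xi$, the $F_\gamma$ define a self-map of
$\prod\PP(V_\gamma)$ that restricts to $\Phi$ on $\calF$. We denote it by
$\Phi$ too.

\begin{lem}\label{lem:frame}
Let two frames differ by $g\in G(A)$, and let $g_\gamma$ be lifts of $g$. Then
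the corresponding operators satisfy
$F'_\gamma=\epsilon_\gamma g_\gamma^{-1}F_\gamma g_{\sigma^{-1}\gamma}$ with
$\epsilon_\gamma\in A^\times$.
\end{lem}

\begin{proof}
Both sides induce the same projective map, so the relation holds with
$\epsilon_\gamma\in A[1/\xi]^\times$. The entries of the matrix of $F_\gamma$
generate the unit ideal of $A$, since its first row is that of $k_\gamma$. The
same holds for $F'_\gamma$. Hence $\epsilon_\gamma$ and $\epsilon_\gamma^{-1}$
belong to $A$.
\end{proof}

\subsection{The partial Hasse invariants}\label{sub:hasse}

Let $\alpha\in\BB$ and $m=m_\alpha$. Since $\langle\alpha,\mu\rangle>0$, the
operator $D_\alpha$ is divisible by $\xi$ on $V'_\alpha$. Thus the image of
$F_\alpha$ modulo $\xi$ spans the line generated by $e_\alpha$. We call this
line \emph{the image of Frobenius}. Consider the composite
\[
\Psi_\alpha=F_\alpha F_{\sigma^{-1}\alpha}\cdots F_{\sigma^{1-m}\alpha}\colon\;
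V_{\alpha^-}\otimes A\longrightarrow V_\alpha\otimes A .
\]
For $z\in V'_{\alpha^-}\otimes A$ it has the form
\begin{equation}\label{eq:psi}
\Psi_\alpha(e_{\alpha^-}+z)=(h_\alpha+b_\alpha\varphi^mz)\,e_\alpha
+\xi\,(c_\alpha+d_\alpha\varphi^mz).
\end{equation}
Here $h_\alpha\in A$, and $b_\alpha$, $c_\alpha$, $d_\alpha$ are respectively a
linear form on, a vector in, and an endomorphism of $V'_\alpha\otimes A$.

Modulo $(p,\xi)$, the map $\Psi_\alpha$ sends the image of Frobenius at
$\alpha^-$ to that at $\alpha$, and $h_\alpha$ is its coefficient. By
Lemma~\ref{lem:frame}, the ideal generated by $h_\alpha$ in $A/(p,\xi)$ does
not depend on the frame.

Let $\Spf R$ be an affine open of $\gerX$ which is \'etale over a torus, with
the resulting lift of Frobenius. The prism $(R[\![x]\!],(p-x))$, with
$\varphi(x)=x^p$, has reduction $R/p$. So we obtain a locally principal ideal
$\Ha_\alpha$ of $R/p$. Every prism $(A,(\xi))$ over $R$ has a faithfully flat
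cover that receives a map from $R[\![x]\!]$. It follows that $\Ha_\alpha$ pulls
back to $(h_\alpha)$ in $A/(p,\xi)$. In particular these ideals glue over the
special fibre of $\gerX$. We call them the \emph{partial Hasse invariants}.
Hasse invariants have been built from iterates of Frobenius on a line in
\cite{GN,Her}; see also \cite{CSP}.

\begin{rmk}
For $G={\rm GSp}_{2g}$, the operator $F_\alpha$ comes from the $g$-th exterior
power of prismatic $H^1$. By the Hodge--Tate comparison \cite{BS}, the image of
Frobenius is $\det H^1(\calO)$, and $\Ha_\alpha$ is generated by the
determinant of the Hasse--Witt matrix. In the Hilbert case one finds in the
same way the partial Hasse invariants of \cite{GK}.
\end{rmk}

\subsection{The $\mu$-ordinary locus}

A point of $\gerX(\FF)$ gives, on the prism $(W,(p))$, an element
$\mu(p)^{-1}k$ of $G(W[1/p])$. Let $\chi$ be the dominant representative of the
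negative of its Newton point, and let $\bar\mu$ be the average of the
$\sigma$-conjugates of $\mu$. By Mazur's inequality \cite{RR}, $\bar\mu-\chi$
is a non-negative combination of simple coroots. The point is
\emph{$\mu$-ordinary} if $\chi=\bar\mu$.

\begin{prop}\label{prop:ord}
A point of $\gerX(\FF)$ is $\mu$-ordinary if and only if no $\Ha_\alpha$
vanishes at it.
\end{prop}

\begin{proof}
Let $O$ be the $\sigma$-orbit of $\alpha\in\BB$. The $F_\gamma$ make
$\bigoplus_{\gamma\in O}V_\gamma$ a crystal with smallest slope
$\langle\varpi_\alpha,\bar\mu-\chi\rangle$. This slope is zero exactly when
Frobenius is not nilpotent modulo $p$. By \eqref{eq:psi}, that happens exactly
when $h_\beta$ is a unit for all $\beta\in O\cap\BB$.

So the $\Ha_\alpha$ are all non-zero if and only if $\bar\mu-\chi$ involves
only the coroots of $\Delta-\Sigma$. These coroots are orthogonal to $\bar\mu$
for an invariant inner product. In that case
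$(\bar\mu-\chi,\bar\mu-\chi)=-(\chi,\bar\mu-\chi)\leq0$, and so $\chi=\bar\mu$.
\end{proof}

\section{Valuations on $X$ and $Y$}

\subsection{Level structures as fixed points}\label{sub:fixed}

The \'etale realization of the prismatic torsor is a $G(\ZZ_p)$-torsor $\TT$ on
$X$. For a Shimura variety it is the tower at $p$ \cite{IKY}. We set
\[
Y_n=\TT\times^{G(\ZZ_p)}\calF(\ZZ/p^n).
\]

A \emph{test object} is an affinoid perfectoid $S=\Spa(R,R^+)$ over $C$, with a
map $\Spf R^+\to\gerX$ and a frame on $A=W(R^{\flat+})$, where
\[
\xi=p-[t].
\]
Every open subspace of $X$ has a pro-\'etale cover by test objects. The element
$\xi$ is a unit in $W(R^\flat)$, and by definition
$\TT(S)=\{g\in G(W(R^\flat)):\Phi(g)=g\}$. Consequently the sections of $Y_n$
over $S$ are
\begin{equation}\label{eq:fixed}
Y_n(S)=\{y\in\calF(W_n(R^\flat)):\Phi(y)=y\}.
\end{equation}
Indeed, both sides satisfy finite \'etale descent. Over a cover that
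trivializes $\TT$ modulo $p^n$, the map $\Phi$ is conjugate to $\varphi$, whose
fixed points are the locally constant functions with values in
$\calF(\ZZ/p^n)$.

\subsection{The valuation vectors}\label{sub:val}

For a rank one point $x$ of $X$, put
$\nu_\alpha(x)=\min\{1,v(\tilde h_\alpha(x))\}$, where $\tilde h_\alpha$ lifts
a local generator of $\Ha_\alpha$. For $H\in(\QQ\cap[0,1))^\BB$, the
inequalities $|\tilde h_\alpha|\geq|p|^{H_\alpha}$ define an open subspace
$X[H]$ that does not depend on the lifts. Note that
$\Gamma_{n+1}\subset\Gamma_n\subset[0,1)^\BB$. We define
\[
\calU_n=\bigcup_{H\in\Gamma_n\cap\QQ^\BB}X[H].
\]
By Proposition~\ref{prop:ord}, $X[0]$ is the $\mu$-ordinary locus. Since
$R^+/p=R^{\flat+}/t$, a test object maps to $X[H]$ if and only if
\begin{equation}\label{eq:divides}
h_\alpha\bmod p\ \text{ divides }\ t^{H_\alpha}\ \text{ in }R^{\flat+},
\qquad\forall\alpha\in\BB .
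\end{equation}

Let $y$ be a rank one point of $Y_1$. Choose a geometric point
$\Spa(C',\calO_{C'})$ above it, put $K=C'^\flat$, and choose a frame. Then $y$
is a $\Phi$-fixed point of $\calF(K)=\calF(\calO_K)$. Let
$w_\gamma\in V_\gamma\otimes\calO_K$ be a primitive generator of its
$\gamma$-component. We have
\[
\Psi_\alpha(w_{\alpha^-})=\lambda_\alpha w_\alpha,\qquad
0\neq\lambda_\alpha\in\calO_K,
\]
and we put $\nu_\alpha(y)=v(\lambda_\alpha)$. By Lemma~\ref{lem:frame}, this is
independent of the choices. These numbers play the role of the weighted partial
degrees of \cite{Her}.

\section{The canonical subgroup}

\subsection{Some rings of Witt vectors}\label{sub:rings}

Fix $n\geq1$, a rational $H\in\Gamma_n$, and a test object $S$ over $X[H]$. Put
$\ell_\alpha=H_\alpha+q_\alpha H_{\alpha^-}$. Define
\[
\delta_{\alpha,1}=\ell_\alpha,\qquad
\delta_{\alpha,i+1}=\max\{\delta_{\alpha,i},\,q_\alpha\delta_{\alpha^-,i}\},
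\qquad r_{\alpha,i}=\delta_{\alpha,1}+\dots+\delta_{\alpha,i},
\]
with $r_{\alpha,0}=0$.

\begin{lem}\label{lem:numbers}
There is a rational $\epsilon>0$ such that, for all $\alpha\in\BB$:
\begin{enumerate}
\item $r_{\alpha,i}+r_{\alpha,j}\leq r_{\alpha,i+j}$ for $i,j\geq0$;
\item $\ell_\alpha+q_\alpha r_{\alpha^-,i}\leq r_{\alpha,i+1}$ for $i\geq0$;
\item $q_\alpha-\ell_\alpha-q_\alpha r_{\alpha^-,i}\geq\epsilon-r_{\alpha,i}$
for $0\leq i\leq n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\delta_{\alpha,i}$ is non-decreasing in $i$. Part (2)
follows by summing the inequalities
$\delta_{\alpha,j+1}\geq q_\alpha\delta_{\alpha^-,j}$.

For $i=0$, part (3) holds because $H\in\Gamma_1$. Let $1\leq i\leq n-1$. By
induction, each $\delta_{\beta,i}$ has the form
$\ell_\gamma q_{\gamma^{+1}}\cdots q_{\gamma^{+j}}$ with
$0\leq j\leq i-1\leq n-2$. As $H\in\Gamma_n$, this number is less than $1$. By
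(2),
\[
q_\alpha-\ell_\alpha-q_\alpha r_{\alpha^-,i}
=q_\alpha(1-\delta_{\alpha^-,i})-(\ell_\alpha+q_\alpha r_{\alpha^-,i-1})
\geq q_\alpha(1-\delta_{\alpha^-,i})-r_{\alpha,i},
\]
and the first term on the right is positive.
\end{proof}

Let $A_n=W_n(R^{\flat+})$ and $E=W_n(R^\flat)=A_n[1/[t]]$. Give $E$ the
topology in which the $[t^a]A_n$ are a basis of neighbourhoods of $0$. It is
complete and Hausdorff. Define
\[
\Lambda_\alpha=\sum_{i=0}^{n-1}p^i[t^{-r_{\alpha,i}}]A_n,\qquad
\gern_{\alpha,j}=[t^\epsilon]\Lambda_\alpha+(\Lambda_\alpha\cap p^jE).
\]
By Lemma~\ref{lem:numbers}(1), $\Lambda_\alpha$ is a subring of $E$. It is open
and bounded, hence complete. The $\gern_{\alpha,j}$ are ideals of
$\Lambda_\alpha$, with $\gern_{\alpha,0}=\Lambda_\alpha$ and
$\gern_{\alpha,n}=[t^\epsilon]\Lambda_\alpha$. The elements of
$\gern_{\alpha,1}$ are topologically nilpotent, so
$1+\gern_{\alpha,1}\subset\Lambda_\alpha^\times$.

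\begin{lem}\label{lem:T}
The additive map $T_\alpha(u)=[t^{-\ell_\alpha}]\varphi^{m_\alpha}(\xi u)$
satisfies
\[
T_\alpha(\gern_{\alpha^-,j})\subset\gern_{\alpha,j+1}\quad(j\geq0),\qquad
T_\alpha([t^a]\Lambda_{\alpha^-})\subset[t^{pa}]\Lambda_\alpha\quad(a\geq0).
\]
\end{lem}

\begin{proof}
We have
\[
T_\alpha(u)=p[t^{-\ell_\alpha}]\varphi^{m_\alpha}(u)
-[t^{q_\alpha-\ell_\alpha}]\varphi^{m_\alpha}(u).
\]
Let $u\in\Lambda_{\alpha^-}$. The first term lies in $\Lambda_\alpha$ by
Lemma~\ref{lem:numbers}(2), and it lies in $p^{j+1}E$ if $u\in p^jE$. The
second term lies in $[t^\epsilon]\Lambda_\alpha$ by
Lemma~\ref{lem:numbers}(3). Finally,
$T_\alpha([t^a]u)=[t^{q_\alpha a}]T_\alpha(u)$.
\end{proof}

\subsection{The Key Lemma}

Let $\calB_\alpha\subset\PP(V_\alpha)(E)$ be the set of lines spanned by the
vectors
\[
e_\alpha+\xi[t^{-H_\alpha}]u,\qquad u\in V'_\alpha\otimes\Lambda_\alpha .
\]
Since $\xi$ is a unit in $E$, the line determines $u$. We use $u$ as a
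coordinate on $\calB_\alpha$.

\begin{lem}[Key Lemma]\label{lem:key}
The map $\Psi_\alpha$ takes $\calB_{\alpha^-}$ into $\calB_\alpha$. Under a
composite of $n+j$ consecutive maps $\Psi$, the images of any two points have
coordinates congruent modulo $[t^{p^j\epsilon}]$. Hence there is a unique
family of lines $L_\alpha\in\calB_\alpha$ with
$\Psi_\alpha(L_{\alpha^-})=L_\alpha$ for all $\alpha\in\BB$.
\end{lem}

\begin{proof}
By \eqref{eq:divides}, there are $\tau\in R^{\flat+}$, invertible in $R^\flat$,
and $a\in A_n$ such that
\[
[\tau]h_\alpha=[t^{H_\alpha}]+pa .
\]
Let $z=\xi[t^{-H_{\alpha^-}}]u$ with
$u\in V'_{\alpha^-}\otimes\Lambda_{\alpha^-}$. Then
$\varphi^{m_\alpha}z=[t^{H_\alpha}]T_\alpha u$. Multiply \eqref{eq:psi} by
$[\tau]$. We find that the image line has coordinate
\[
\Theta_\alpha(u)=
\frac{[\tau]\,(c_\alpha+[t^{H_\alpha}]d_\alpha T_\alpha u)}
{1+p[t^{-H_\alpha}]a+[\tau]\,b_\alpha T_\alpha u}.
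\]
Since $H_\alpha\leq r_{\alpha,1}$, we have
$p[t^{-H_\alpha}]\in\gern_{\alpha,1}$. By Lemma~\ref{lem:T}, the entries of
$T_\alpha u$ lie in $\gern_{\alpha,1}$. So the denominator is a unit of
$\Lambda_\alpha$, and $\Theta_\alpha(u)\in V'_\alpha\otimes\Lambda_\alpha$.

The formula shows that if $T_\alpha u$ and $T_\alpha u'$ are congruent modulo
an ideal of $\Lambda_\alpha$, then so are $\Theta_\alpha(u)$ and
$\Theta_\alpha(u')$. By Lemma~\ref{lem:T}, any two points become congruent
modulo $[t^\epsilon]$ after $n$ steps, and each further step multiplies the
exponent by at least $p$. The last assertion follows by completeness.
\end{proof}

For the remaining $\gamma\in\Sigma$, define successively
$L_\gamma=F_\gamma(L_{\sigma^{-1}\gamma})$. Then $L=(L_\gamma)$ is a
$\Phi$-fixed point of $\prod\PP(V_\gamma)(E)$. By uniqueness, its formation
commutes with maps of test objects. We still have to show that it lies on
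$\calF$ and that it does not depend on the choices made.

\begin{prop}\label{prop:attract}
Let $S=\Spa(C',\calO_{C'})$ with $C'$ algebraically closed, and let $\kappa$ be
the residue field of $C'$. There is a dense Zariski open subset
$\Omega\subset\calF(\kappa)$ such that
\[
\lim_{N\to\infty}\Phi^N(y)=L
\]
for every $y\in\calF(A_n)$ with reduction in $\Omega$. In particular,
$L\in\calF(E)$, and $L$ does not depend on the frame, on $H$, or on $t$.
\end{prop}

\begin{proof}
Let $\gamma\in\Sigma$, and let $j\geq1$ be least such that
$\alpha=\sigma^j\gamma\in\BB$. Then $j\leq m_\alpha$. For
$w\in V_\gamma\otimes A_n$ we can write
\[
F_\alpha\cdots F_{\sigma\gamma}(w)=f(\varphi^jw)\,e_\alpha+\xi c(w),
\]
where $f$ is a linear form on $V_\alpha\otimes A_n$ and
$c(w)\in V'_\alpha\otimes A_n$. The element $h_\alpha$ is a value of $f$.
Therefore $f\bmod p=\lambda f_0$, with $f_0$ primitive and
$v(\lambda)\leq H_\alpha$.

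The translates of $e_\alpha$ span $V_\alpha\otimes\kappa$. Hence the reduction
of $f_0\circ\varphi^j$ is non-zero on the $\gamma$-component of all points of a
dense open subset $\Omega_\gamma\subset\calF(\kappa)$. Suppose that $y$ reduces
into $\Omega_\gamma$, and let $w$ generate its $\gamma$-component. Then
$f(\varphi^jw)\bmod p$ divides $t^{H_\alpha}$. As in the proof of the Key
Lemma, $f(\varphi^jw)^{-1}\in[t^{-H_\alpha}]\Lambda_\alpha$. So the
$\alpha$-component of $\Phi^j(y)$ lies in $\calB_\alpha$.

Let $\Omega=\bigcap_\gamma\Omega_\gamma$. For $\beta\in\BB$, the
$\beta$-component of $\Phi^N(y)$ comes from the $\sigma^{-N}\beta$-component of
$y$. For $N$ large, it is thus the image of a point of some $\calB_\alpha$
under a composite of maps $\Psi$, whose length tends to infinity with $N$. By
the Key Lemma it converges to $L_\beta$. The other components converge because
the $F_\gamma$ are continuous.

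The subset $\calF(E)$ is cut out by multihomogeneous equations, so it contains
the limit $L$. Finally, $\calF(A_n)\to\calF(\kappa)$ is surjective, and any two
dense open subsets of $\calF(\kappa)$ meet. So the limit is intrinsic to the
torsor over $A_n$ and its Frobenius.
\end{proof}

\subsection{The main theorem}

\begin{thm}[Theorem A]\label{thm:main}
There is a unique section $s_n\colon\calU_n\to Y_n$ whose value at each rank
one geometric point is the flag of Proposition~\ref{prop:attract}. The section
$s_{n+1}$ lifts $s_n$. Over $X[0]$, the lines $L_\alpha$ are defined over
$A_n$, and the $\Psi_\alpha$ take generators of them to generators.
\end{thm}

\begin{proof}
Let $S$ be a test object over $X[H]$, with $H\in\Gamma_n$ rational. The ring
$R^\flat$ embeds in the product of the fields $C'^\flat$ attached to the rank
one geometric points of $S$. Hence $E$ embeds in $\prod W_n(C'^\flat)$. By
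Proposition~\ref{prop:attract}, the ideal of $E$ which expresses the condition
$L\in\calF$ vanishes in each factor, so it is zero. By \eqref{eq:fixed}, $L$ is
a section of $Y_n$ over $S$.

Cover $\calU_n$ in the pro-\'etale topology by such test objects $S_i$. The
locus in $S_i\times_XS_j$ where the two sections agree is open and closed,
because $Y_n\to X$ is finite \'etale. By Proposition~\ref{prop:attract} it
contains every rank one point, so it is the whole space. Thus the sections
descend to $\calU_n$. The same argument gives uniqueness. Compatibility in $n$
follows by reducing the limit modulo $p^n$.

If $H=0$, then $\Lambda_\alpha=A_n$, and the coefficient of $e_\alpha$ in
\eqref{eq:psi} is a unit of $A_n$ along $\calB_{\alpha^-}$. This gives the last
assertion.
\end{proof}

\subsection{Properties of the canonical subgroup}

We use the notation of \S\ref{sub:val}. The following theorem contains parts
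(1) and (2) of Theorem~B.

\begin{thm}\label{thm:image}
Let $y$ be a rank one point of $Y_1$, and let $x=\pi(y)$. Then
$\nu(y)\in\Gamma_1$ if and only if $x\in\calU_1$ and $y=s_1(x)$. In that case
$\nu(y)=\nu(x)$, and for $\alpha\in\BB$ one can take
$w_\alpha=e_\alpha+z_\alpha$ with $z_\alpha\in V'_\alpha\otimes\calO_K$ and
$v(z_\alpha)\geq1-\nu_\alpha(x)$.
\end{thm}

\begin{proof}
For $n=1$, the set $\calB_\alpha$ consists of the lines spanned by
$e_\alpha+z$ with $v(z)\geq1-H_\alpha$. If $w_\alpha=e_\alpha+z_\alpha$ for all
$\alpha\in\BB$, then \eqref{eq:psi} gives
\begin{equation}\label{eq:lambda}
\lambda_\alpha=h_\alpha+b_\alpha\varphi^{m_\alpha}z_{\alpha^-}.
\end{equation}

Suppose that $\nu(y)\in\Gamma_1$. The $V'_\alpha$-component of
$\lambda_\alpha w_\alpha$ is divisible by $t$, and $v(\lambda_\alpha)<1$. So we
may take $w_\alpha=e_\alpha+z_\alpha$ with $v(z_\alpha)\geq1-\nu_\alpha(y)$.
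The last term of \eqref{eq:lambda} then has valuation at least
$q_\alpha(1-\nu_{\alpha^-}(y))$, which exceeds $\nu_\alpha(y)$. Hence
$\nu_\alpha(x)=\nu_\alpha(y)$. The uniqueness in the Key Lemma, for any
rational $H\geq\nu(y)$ in $\Gamma_1$, gives $y=s_1(x)$.

Conversely, let $y=s_1(x)$. Letting $H$ decrease to $\nu(x)$, we get
$v(z_\alpha)\geq1-\nu_\alpha(x)$. Now \eqref{eq:lambda} gives
$\nu(y)=\nu(x)\in\Gamma_1$.
\end{proof}

Suppose next that $\gerX$ comes from a Shimura variety as in \cite{IKY}, and
that $\mu$ is defined over $\ZZ_p$. Then $\mu$ is minuscule, $\Sigma=\BB$, and
$\alpha^-=\sigma^{-1}\alpha$. Given a classical point $x\in\calU_1$, lift it to
a point $\tilde x$ of $\TT$ that carries the base point of $\calF(\FF_p)$ to
$s_1(x)$. The \emph{Hecke translate along $s_1(x)$} is the image $x'\in X$ of
$\tilde x\,\mu(p)^{-1}$. It is the counterpart of the quotient by the canonical
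subgroup.

\begin{thm}[Theorem B(3)]
If $x\in\calU_2$, then $\nu_\alpha(x')=p\,\nu_{\alpha^-}(x)$ for all
$\alpha\in\BB$.
\end{thm}

\begin{proof}
Work over $A=W(\calO_K)$, where $K=C^\flat$, and write
$\nu_\alpha=\nu_\alpha(x)$. Change the trivialization of the torsor at $x$ so
that $s_1(x)$ becomes the base point of $\calF(\calO_K)$. Then $\Phi=g\varphi$,
where $g\in G(A[1/\xi])$ and $g\bmod p\in P(K)$. The transported operators
satisfy $F_\alpha(e_{\alpha^-})\equiv\lambda_\alpha e_\alpha\pmod p$, and
$v(\lambda_\alpha)=\nu_\alpha$ by Theorem~\ref{thm:image}.

Put $g'=\mu(p)g\mu(p)^{-1}$. As $\mu$ is minuscule, conjugation by $\mu(p)$
takes the preimage of $P(K)$ in $G(W(K))$ into $G(W(K))$. Hence
\[
g'\in G(W(K))\cap G(A[1/p\xi])=G(A[1/\xi]).
\]
If $\tilde x$ is given by a solution $\tilde g\in G(W(K))$ of
$g\varphi(\tilde g)=\tilde g$, then $\tilde g\bmod p\in P(K)$, and
$\mu(p)\tilde g\mu(p)^{-1}$ is an integral solution for $g'$. So the torsor
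defined by $g'$ agrees with the torsor at $x$ after inverting $p$, and its
\'etale lattice is that of $x'$. By Fargues' theorem, a finite free
Breuil--Kisin--Fargues module is determined by its \'etale lattice and its
$B_{\rm dR}^+$-lattice. At a classical point the latter depends only on the
rational Galois representation \cite[\S4]{BMS}. Therefore $g'$ defines the
torsor at $x'$.

Lift $\mu(p)$ to each $V_\alpha[1/p]$ so that it fixes $e_\alpha$, and put
$F'_\alpha=\mu(p)F_\alpha\mu(p)^{-1}$. The first row of the matrix of
$F'_\alpha$ is congruent to $(\lambda_\alpha,0,\dots,0)$ modulo $p$. After
passing to a frame at $x'$, the operator $F'_\alpha$ agrees with that of the
frame up to a scalar in $A[1/p\xi]^\times=p^\ZZ\xi^\ZZ A^\times$. Comparing
determinants, we see that the scalar is in $A^\times$.

In this frame we therefore have, after changing $\lambda_\alpha$ by a unit,
primitive linear forms $f_\alpha$ on $V_\alpha\otimes\calO_K$ with
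$f_\alpha(F'_\alpha w)=\lambda_\alpha f_{\alpha^-}(w)^p$. We also have
$F'_\alpha w\equiv\rho_\alpha(\varphi w)e_\alpha\pmod t$ for a primitive linear
form $\rho_\alpha$. Thus
\[
f_\alpha(e_\alpha)\,\rho_\alpha(\varphi w)\equiv
\lambda_\alpha f_{\alpha^-}(w)^p\pmod t,
\qquad w\in V_{\alpha^-}\otimes\calO_K .
\]
Minimizing the valuation over $w$ gives $v(f_\alpha(e_\alpha))=\nu_\alpha$. Now
take $w=e_{\alpha^-}$. Then $\rho_\alpha(\varphi w)$ is the partial Hasse
invariant at $x'$. The right hand side has valuation
$\nu_\alpha+p\nu_{\alpha^-}$, which is less than $1$ because $x\in\calU_2$. The
formula follows.
\end{proof}

\section{Optimality}

In \cite{GK}, optimality in level $p$ is obtained by restricting to a modular
curve. A general Shimura variety contains no suitable curve, so we restrict to
a formal disc instead.

\subsection{A family in one parameter}\label{sub:family}

\begin{dfn}\label{dfn:versal}
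Give $W[\![u,x]\!]$ the Frobenius $u\mapsto u^p$, $x\mapsto x^p$. We call
$\gerX$ \emph{versal} if $\mu$ is minuscule and the following holds. For every
$k\in G(W[\![u,x]\!])$ there is a morphism $\Spf W[\![u]\!]\to\gerX$ such that
the torsor on the prism $(W[\![u,x]\!],(p-x))$ has a frame with matrix $k$.
\end{dfn}

The Shimura varieties of \cite{IKY} are versal, by three known results. First,
for minuscule $\mu$, evaluation on this prism is an equivalence between
$G$-$F$-gauges of type $\mu$ over $W[\![u]\!]$ and torsors of type $\mu$
\cite{Ito}. Second, every such gauge over $\FF$ occurs at a point of the
special fibre; that is, all central leaves are non-empty \cite{MY}. Third, the
deformations of that point along nilpotent thickenings are the same as the
deformations of its gauge \cite{IKY}.

Let $O$, $q=p^m$ and $H$ be as in Theorem~C, and put $c=q^{2-n}/(q+1)$. A
$\sigma$-stable pinning gives homomorphisms $\iota_\gamma\colon\SL_2\to G_W$,
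$\gamma\in O$, which are permuted by $\sigma$. They commute, because the roots
of $O$ are simple and orthogonal. Choose the disc with
\[
k=\prod_{\alpha\in O\cap\BB}\iota_\alpha
\begin{pmatrix}u&-1\\1&0\end{pmatrix}.
\]
For $\gamma\in O$, the group $\iota_\gamma(\SL_2)$ acts by the standard
representation on a plane $\langle e_\gamma,e'_\gamma\rangle\subset V_\gamma$,
and the other factors act trivially on that plane. For $\gamma\notin O$, all
the factors fix $e_\gamma$. Hence $h_\alpha=1$ for $\alpha\notin O$, while
\begin{equation}\label{eq:sl2}
\Psi_\alpha(e_{\alpha^-}+ze'_{\alpha^-})=(u-\varphi^mz)\,e_\alpha+\xi e'_\alpha,
\qquad\alpha\in O\cap\BB .
\end{equation}

Fix a rational $c'$ with $0<c'<c$. Let $S=\Spa(R,R^+)$ be the untilt over $C$
of the perfectoid annulus $c'\leq v(\eta)\leq c$ over $C^\flat$, with
coordinate $\eta$. The map of prisms $u\mapsto[\eta]$, $x\mapsto[t]$ makes $S$
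a test object over $X[H]$. Let $K$ be the completed residue field of $S^\flat$
at the Gauss point of $v(\eta)=c$. The residue field of $K$ is
$\FF(\theta^{1/p^\infty})$, where $\theta$ is the class of $\eta/t^c$. Put
\[
\ell=(q+1)c=q^{2-n},\qquad r_i=\ell\,\frac{q^i-1}{q-1},\qquad
a_0=1-c,\qquad a_i=-c-r_{i-1}\quad(i\geq1).
\]

\begin{lem}\label{lem:reduce}
If Theorem~C fails, there is $z=\sum_{i<n}p^i[z_i]\in W_n(K)$ such that
\begin{equation}\label{eq:z}
z\,([\eta]-\varphi^mz)=p-[t],\qquad v(z_i)\geq a_i\quad(0\leq i\leq n-2).
\end{equation}
\end{lem}

\begin{proof}
A section over $X[H]$ gives a $\Phi$-fixed point $y\in\calF(W_n(R^\flat))$. Let
$S'=\Spa(R',R'^+)\subset S$ be the locus $v(\eta)=c'$. It maps to $\calU_n$.
The map $R^\flat\to R'^\flat$ is injective, as one sees on Laurent expansions
in $\eta^{1/p^\infty}$. So any closed condition satisfied by $y$ over $S'$ is
satisfied over $S$.

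Over $S'$, the point $y$ is $s_n$. Run the iteration of the Key Lemma from the
lines $\langle e_\alpha\rangle$. By \eqref{eq:sl2}, the components of $y$ at
$\alpha\in O\cap\BB$ lie in the planes $\langle e_\alpha,e'_\alpha\rangle$ and
all define the same point of $\PP^1$. The same is then true over $S$. We obtain
a point $z\in\PP^1(W_n(K))$ fixed by $z\mapsto\xi/([\eta]-\varphi^mz)$. This
map sends $\infty$ to $0$, so $z\in W_n(K)$, and $z$ satisfies the equation.

Let $n\geq2$. Then $H\in\Gamma_{n-1}$, and $y\bmod p^{n-1}$ equals $s_{n-1}$
over $S'$, hence over $S$. For this $H$ we have $r_{\alpha,i}=r_i$ when
$\alpha\in O\cap\BB$. So $z\bmod p^{n-1}$ belongs to
\[
\xi[t^{-c}]\Lambda_\alpha\subset\sum_{i\leq n-2}p^i[t^{a_i}]W_{n-1}(\calO_K).
\]
The inclusion holds because $r_i-r_{i-1}\leq1$ in this range. Since the $a_i$
decrease, the right hand side consists of the elements whose $i$-th digit has
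valuation at least $a_i$.
\end{proof}

\subsection{The obstruction at the Gauss point}

The next proposition completes the proof of Theorem~C.

\begin{prop}
The system \eqref{eq:z} has no solution in $W_n(K)$.
\end{prop}

\begin{proof}
Let $n=1$, and put $z=t^{1/(q+1)}w$. The equation becomes
$w^{q+1}-(\eta/t^c)w=1$. So $w$ is integral, and its reduction satisfies
$\bar w^{q+1}-\theta\bar w=1$. This equation is separable, so
$\bar w\in\FF(\theta)$. Then $\bar w$ is a unit of $\FF[\theta]$, hence a
constant, which is impossible.

Let $n\geq2$. Write $z=z^\circ+p^{n-1}[y]$ with
$z^\circ=\sum_{i\leq n-2}p^i[z_i]$. The equation reads
\begin{equation}\label{eq:last}
p^{n-1}\big[(\eta-z_0^q)\,y-z_0\,y^q\big]=Z,\qquad
Z:=p-[t]-[\eta]z^\circ+z^\circ\varphi^mz^\circ .
\end{equation}

\medskip

\noindent\emph{Step 1: the leading terms of $Z$.} Put $b_i=a_i+c$. Thus $b_0=1$
and $b_i=-r_{i-1}$ for $i\geq1$, and the $b_i$ decrease strictly. Let
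$M=\sum p^i[t^{b_i}]W_n(\calO_K)$, and let $M^+\subset M$ be the submodule of
elements whose $i$-th digit has valuation greater than $b_i$ for every $i$. If
$v(s),v(s')\geq b_i$, then
\[
p^i([s]\pm[s']-[s\pm s'])\in p^{i+1}[t^{b_i}]W_n(\calO_K)\subset M^+ .
\]
So sums in $M/M^+$ can be computed digit by digit.

The product $z^\circ\varphi^mz^\circ$ is the sum of the terms
$p^{j+k}[z_jz_k^q]$ with $0\leq j,k\leq n-2$. Using $r_k=\ell+qr_{k-1}$, we
find
\[
a_j+qa_k-b_{j+k}=
\begin{cases}
q-\ell & k=0,\\
1-q^{k-1}\ell & j=0,\ k\geq1,\\
r_{j+k-1}-r_{j-1}-r_k & j,k\geq1.
\end{cases}
\]
This is zero if $j=1$ and $k\geq1$, and positive otherwise. Hence $Z\in M$, and
\[
Z\equiv p-[t]-\sum_{i=0}^{n-2}p^i[\eta z_i]
+\sum_{i=2}^{n-1}p^i[z_1z_{i-1}^q]\pmod{M^+}.
\]

\medskip

\noindent\emph{Step 2: the lower digits.} Write $s\sim s'$ if $v(s/s'-1)>0$.
Define $N_1=1$ and $N_i=qN_{i-1}+2$, so that $a_i=-N_ic$ for $i\geq1$. By
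\eqref{eq:last}, the digits of $Z$ of index at most $n-2$ vanish. By induction
on $i$, this gives
\[
z_0\sim-t/\eta,\qquad z_i\sim\eta^{-N_i}\quad(1\leq i\leq n-2).
\]
It follows that the last digit of $Z$ is $\sim\eta^{1-N_{n-1}}$. For $n=2$ this
says that it is $\sim1$.

\medskip

\noindent\emph{Step 3: the last digit.} Substitute $y=\eta^{-N_{n-1}}w$ in
\eqref{eq:last}, and divide by $\eta^{1-N_{n-1}}$. Since
$v(z_0^q/\eta)=q-\ell>0$, we get an equation
\[
\kappa_1w^q+\kappa_2w=\kappa_3,\qquad
\kappa_1\sim t\,\eta^{-N},\quad\kappa_2\sim1,\quad\kappa_3\sim1,
\]
where $N=2+(q-1)N_{n-1}=(q+1)q^{n-2}$. As $Nc=1$, the coefficient $\kappa_1$ is
a unit with reduction $\theta^{-N}$. So $w$ is a unit, and
\[
\theta^{-N}\bar w^q+\bar w=1 .
\]
This equation is separable, so $\bar w\in\FF(\theta)$. If $q$ divides $N$, it
shows that $\bar w$ is a $q$-th power in $\FF(\theta)$, and the $q$-th root of
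$\bar w$ solves the same equation with $N/q$ in place of $N$. We may therefore
assume that $N=q+1$.

Let $d$ be the order of $\bar w$ at $\theta=0$. The three terms of the equation
have orders $qd-q-1$, $d$ and $0$. If $d\leq1$, the first is strictly the
smallest. If $d\geq2$, the last is strictly the smallest. In both cases the
equation cannot hold.
\end{proof}

\begin{thebibliography}{BMS}

\bibitem[AM]{AM} A. Abbes and A. Mokrane, \emph{Sous-groupes canoniques et
cycles \'evanescents $p$-adiques pour les vari\'et\'es ab\'eliennes}, Publ.
Math. IH\'ES 99 (2004).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic
Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic
cohomology}, Ann. of Math. 196 (2022).

\bibitem[Bi]{Bij} S. Bijakowski, \emph{Duality, refined partial Hasse
invariants and the canonical filtration}, arXiv:1612.05078.

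\bibitem[BT]{BT} K. Buzzard and R. Taylor, \emph{Companion forms and weight one
forms}, Ann. of Math. 149 (1999).

\bibitem[CSP]{CSP} \emph{Canonical subgroups and perfectoid Shimura varieties},
preprint, arXiv:2612.42188.

\bibitem[Fa]{Fargues} L. Fargues, \emph{La filtration canonique des points de
torsion des groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[GN]{GN} W. Goldring and M.-H. Nicole, \emph{The $\mu$-ordinary Hasse
invariant of unitary Shimura varieties}, arXiv:1305.6956.

\bibitem[GK]{GK} E. Z. Goren and P. L Kassaei, \emph{Canonical subgroups over
Hilbert modular varieties}, J. reine angew. Math. 670 (2012).

\bibitem[Ha]{Hattori} S. Hattori, \emph{Canonical subgroups via Breuil--Kisin
modules}, arXiv:1012.1110.

\bibitem[He]{Her} V. Hernandez, \emph{La filtration canonique des
$\calO$-modules $p$-divisibles}, arXiv:1611.07396.

\bibitem[IKY]{IKY} N. Imai, H. Kato and A. Youcis, \emph{The prismatic
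realization functor for Shimura varieties of abelian type}, arXiv:2310.08472.

\bibitem[It]{Ito} K. Ito, \emph{Prismatic $G$-displays and descent theory},
arXiv:2303.15814.

\bibitem[Ja]{Jantzen} J. C. Jantzen, \emph{Representations of algebraic
groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kas]{Kassaei} P. L Kassaei, \emph{A gluing lemma and overconvergent
modular forms}, Duke Math. J. 132 (2006).

\bibitem[Kat]{Katz} N. M. Katz, \emph{$p$-adic properties of modular schemes
and modular forms}, Lecture Notes in Math. 350, Springer, 1973.

\bibitem[MY]{MY} K. Madapusi and A. Youcis, \emph{On canonicity for integral
models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[Ra]{Rabinoff} J. Rabinoff, \emph{Higher-level canonical subgroups for
$p$-divisible groups}, arXiv:0910.3323.

\bibitem[RR]{RR} M. Rapoport and M. Richartz, \emph{On the classification and
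specialization of $F$-isocrystals with additional structure}, Compositio Math.
103 (1996).

\bibitem[Ta]{Takaya} Y. Takaya, \emph{Geometry around unramified CM points},
arXiv:2609.24667.

\bibitem[Ti]{Tian} Y. Tian, \emph{Canonical subgroups of Barsotti--Tate
groups}, arXiv:math/0606059.

\end{thebibliography}

\end{document}
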